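\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{cor}{Corollary}[section]
\newtheorem{theorem}[cor]{Theorem}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{lemma}[cor]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[cor]{Example}

\newcommand{\rz}{\mathbb R}
\newcommand{\cz}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inn}{\operatorname{int}}
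\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}

\begin{document}
\title{The $h$-principle for Einstein metrics and parallel spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every connected non-compact manifold of dimension at least $4$, the space of metrics with $\Ric=\lambda g$ is weakly contractible, and every such metric given near a compact domain without holes is a smooth limit of global ones. We also prove the $h$-principle for parallel spinors in dimensions $4$ and $8$. In particular, every connected non-compact spin $8$-manifold carries metrics with holonomy $\Spin(7)$, whose Cayley form can be taken in any homotopy class and any cohomology class. The metrics need not be complete.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about extending an Einstein metric, or a parallel spinor, from part of a manifold to all of it. Such objects are real analytic, so an exact extension is the exception. We show that on non-compact manifolds approximate extensions exist, even in families, and we deduce the homotopy type of the space of solutions.

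\subsection*{The extension problem for Einstein metrics}
Fix $\lambda\in\rz$ and call a Riemannian metric \emph{Einstein} if $\Ric=\lambda g$. The basic extension problem is the Cauchy problem. Koiso \cite{ko} proved that analytic solutions of the constraint equations on a hypersurface are induced by a germ of Einstein metric. Ammann, Moroianu and Moroianu \cite{amm} proved the analogous statement for parallel spinors. Both statements fail for smooth data \cite{amm}, \cite{br10}, while uniqueness persists \cite{ah}, \cite{biq}.

On a compact manifold $X$ with boundary, Anderson \cite{an} showed that the moduli space of Einstein metrics is a Banach manifold, provided it is non-empty and $\pi_1(X,\pa X)=0$. An and Huang \cite{anh} studied its local parametrization by boundary data. All these results are local, either on the manifold or in the space of metrics. For linear elliptic equations there is a global counterpart, the Runge theorem of Lax and Malgrange \cite{mal}. This suggests the following question.

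\begin{quote}{\em
(Q1): Can an Einstein metric given near a compact subset of a non-compact manifold $V$ be approximated by Einstein metrics defined on all of $V$? What is the homotopy type of the space of Einstein metrics on $V$?}
\end{quote}

For curvature \emph{inequalities}, questions of this kind are answered by the $h$-principles of Gromov \cite{gr} and Lohkamp \cite{loh}. Their methods modify a metric in one place at a time, which unique continuation forbids for Einstein metrics. Nevertheless the conclusion is the same. In the sequel a \emph{domain} is a compact submanifold of codimension $0$ with smooth boundary, possibly empty or disconnected, and $\DD^r$ is the closed unit ball of $\rz^r$, $r\ge0$. Spaces of tensors carry the topology of $C^\infty$ convergence on compact sets.

\begin{theorem}\label{main}
Let $V$ be a connected non-compact manifold of dimension $n\ge4$, and $N\subset V$ a domain such that $V\setminus N$ has no relatively compact component. Let $g_s$, $s\in\DD^r$, be a continuous family of metrics on $V$ which are Einstein on a fixed neighborhood of $N$, and Einstein on all of $V$ for $s\in\pa\DD^r$. Then there is a continuous family $g'_s$ of Einstein metrics on $V$, with $g'_s=g_s$ for $s\in\pa\DD^r$, which is arbitrarily close to $g_s$ in $C^\infty(N)$.
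\end{theorem}

\begin{cor}\label{cor1}
Let $V$ and $N$ be as above.
\begin{enumerate}[{\rm (i)}]
\item Every Einstein metric defined near $N$ is a limit in $C^\infty(N)$ of Einstein metrics defined on $V$.
\item The space of Einstein metrics on $V$ is weakly contractible.
\item The same is true of the space of Einstein metrics, smooth up to the boundary, on any compact connected manifold $X$ of dimension $n\ge4$ with $\pa X\ne\emptyset$.
\end{enumerate}
\end{cor}

The space of formal solutions of the Einstein equation is contractible, so (ii) is the parametric $h$-principle. It says for instance that any two Ricci-flat metrics on $V$ are joined by a path of Ricci-flat metrics. By (iii), Anderson's moduli space is connected in the smooth category, and the homotopy quotient of the space of Einstein metrics on $X$ by the diffeomorphism group is the classifying space of that group. No condition on $\pi_1$ is needed, although the space of solutions can then be singular (Example \ref{kasner}).

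The bound $n\ge4$ is sharp. In dimension $3$ Ricci-flat metrics are flat, and a flat metric with non-trivial holonomy on a solid torus $N\subset\rz^3$ is not a limit of flat metrics on $\rz^3$.

\subsection*{The extension problem for parallel spinors}
In dimensions $8$ and $4$, a metric and a spin structure together with a unit positive half-spinor (real for $n=8$) define a $\Spin(7)$-structure, resp.\ an $\SU(2)$-structure. On an oriented manifold $V$ these structures are the sections $\Theta$ of a fiber bundle $\cA$. For $n=8$, $\cA$ consists of the $4$-forms which equal the Cayley form in some oriented basis. For $n=4$ it consists of the $\rz^3$-valued $2$-forms which equal the standard hyperk\"ahler triple in some oriented basis. The spinor is parallel if and only if $d\Theta=0$, see \cite{br87}, \cite{joy}.

\begin{quote}{\em
(Q2): Can a nowhere vanishing spinor on a non-compact manifold be deformed, together with the metric, into a parallel one?}
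\end{quote}

On a hypersurface the corresponding question concerns generalized Killing spinors. In dimension $7$ these are the coclosed $G_2$-structures, for which Crowley and Nordstr\"om \cite{cn} proved the $h$-principle. The local structure of the space of hyperk\"ahler triples on a manifold with boundary was described by Fine, Lotay and Singer \cite{fls}. We obtain the following answer to (Q2).

\begin{theorem}\label{spin}
Let $V$ be a connected non-compact oriented manifold of dimension $n\in\{4,8\}$, and $a$ a de Rham class of degree $n/2$, with values in $\rz^3$ if $n=4$.
\begin{enumerate}[{\rm (i)}]
\item The inclusion of the closed sections of $\cA$ representing $a$ into the space of all sections of $\cA$ is a weak homotopy equivalence. So is the inclusion of all closed sections.
\item Let $N$ be as in Theorem \ref{main}, and let $\Theta$ be a section which near $N$ is closed and represents $a$. Then $\Theta|_N$ is a limit in $C^\infty(N)$ of closed sections on $V$ which represent $a$ and are homotopic to $\Theta$.
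\end{enumerate}
\end{theorem}

\begin{cor}\label{cor2}
Every connected non-compact spin $8$-manifold carries a metric with holonomy equal to $\Spin(7)$. The homotopy class and the cohomology class of its Cayley form can be prescribed arbitrarily.
\end{cor}

The metrics in these statements are in general incomplete, as the Cheeger--Gromoll theorem already requires when $\lambda=0$. We do not treat the holonomy groups $G_2$, $\SU(k)$ with $k\ge3$, or $\mathrm{Sp}(k)$ with $k\ge2$.

\subsection*{Outline of the proof}
We build $V$ from $N$ by attaching handles of index at most $n-1$. Since we may apply isotopies, it is enough to solve the equation on an arbitrarily thin neighborhood of the core of each handle. This scheme is borrowed from the soft Oka principle of Forstneri\v c and Slapar \cite{fs}. It requires three ingredients.

If the core is a hypersurface, the constraint equations must first be solved on it, with data prescribed near its boundary. In Lorentzian signature the positive mass theorem obstructs this. In Riemannian signature, oscillations of the metric and of the Weingarten tensor contribute to the energy with opposite signs, and we show in Section \ref{secC} that they can absorb any error. The mechanism is that of high-frequency backreaction \cite{hl}, \cite{tou}. We also use Bogovski\u\i\ operators, as Mao, Oh and Tao \cite{mot} do for the Lorentzian constraints.

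In Section \ref{secH} we pass from the core to a neighborhood. We regard the Einstein tensor outside that neighborhood as an unknown, subject to the Bianchi identity. The resulting operator is surjective, uniformly in the thickness of the handle, if there are no local Killing fields. The proof uses duality and unique continuation, as in \cite{an} and \cite{cs}.

In Section \ref{secK} we remove the local Killing fields from a family of Einstein metrics. They can cause quadratic singularities in the space of solutions, as in general relativity \cite{arms}. We show that the relevant quadratic map is indefinite enough for any compact family to be pushed off the singular set.

Theorem \ref{main} is proved in Section \ref{secM}. Parallel spinors are treated in Section \ref{secS}, where the same scheme becomes much shorter.

\section{The linearized Einstein equation}

A \emph{family} of tensors is always continuous, with compact metrizable parameter space $S$. A property holds \emph{near} a set if it holds on a neighborhood independent of the parameter. We fix $p>2n$ and denote the conjugate exponent by $p'$.

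For a symmetric $2$-tensor $k$, let $k^\sharp$ be the tensor density obtained by raising both indices and multiplying by $dv_g$. A dot denotes its contraction with a covariant tensor. Set
\[G(g):=\Ric-\tfrac12\big(\Scal-(n-2)\lambda\big)g,\qquad \cG(g):=G(g)^\sharp .\]
Then $g$ is Einstein if and only if $\cG(g)=0$. Up to sign, $\cG$ is the gradient of the Einstein--Hilbert functional, so its linearization $L=L_g$ is formally self-adjoint. By naturality,
\begin{equation}\label{nat}
L(\cL_Zg)=\cL_Z\cG(g)
\end{equation}
for every vector field $Z$. We regard the divergence $\delta h=\delta_gh$ as a vector field and put
\[\cP h:=Lh+(\cL_{\delta h}g)^\sharp.\]
This operator is elliptic. Indeed, at a covector $\xi\neq0$ the symbol of $L$ is invertible on $\{h:h(\xi,\cdot)=0\}$ and vanishes on the tensors $\xi\odot v$, and for the second term it is the other way round.

The \emph{flux} of $g$ through a hypersurface with unit normal $\nu$ is defined by $\cF(g)Y:=2G(g)(\nu,Y)\,dv$, for vector fields $Y$ along the hypersurface. We write $\cF'$ for its linearization at $g$. The Bianchi identity gives, for a relatively compact Lipschitz open set $\Delta$, smooth $g,h$ and $X\in W^{1,p'}(\Delta)$,
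\begin{align}
\int_\Delta\cG(g)\cdot\cL_Xg&=\int_{\pa\Delta}\cF(g)X,\label{b1}\\
\int_\Delta Lh\cdot\cL_Xg+\cG(g)\cdot\cL_Xh&=\int_{\pa\Delta}\cF'(h)X.\label{b2}
\end{align}
By approximation, these identities hold for $g,h\in W^{2,p}$ which are smooth near $\pa\Delta$. We shall also use Korn's inequality on Lipschitz open sets \cite{adm},
\begin{equation}\label{korn}
\|X\|_{W^{1,p'}(\Delta)}\le c\big(\|\cL_Xg\|_{L^{p'}(\Delta)}+\|X\|_{L^{p'}(\Delta)}\big),
\end{equation}
and the accompanying fact that $X\in W^{1,p'}_{\rm loc}(\Delta)$ lies in $W^{1,p'}(\Delta)$ if $\cL_Xg\in L^{p'}(\Delta)$. By \eqref{korn} and Rellich's theorem, having no Killing field on $\Delta$ is an open condition on $g\in W^{2,p}$.

We call an Einstein metric \emph{asymmetric} if it has no non-zero Killing field on any open subset. A tensor is \emph{pure gauge} on an open set if it equals $\cL_Xg$ there, for some $X\in W^{1,p'}_{\rm loc}$.

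\begin{lemma}\label{uc}
Let $g$ be Einstein on a connected manifold $U$.
\begin{enumerate}[{\rm (i)}]
\item Germs of Killing fields can be continued along every path. Hence asymmetry can be tested on a single ball, and is an open condition among Einstein metrics.
\item Let $k\in L^{p'}_{\rm loc}$ be a weak solution of $Lk=0$ which is pure gauge on some non-empty open set. Then local solutions $X$ of $\cL_Xg=k$ exist near every point and can be continued along every path. If $g$ is asymmetric, there is a unique solution on $U$.
\item Let $g$ be asymmetric, and let $Y$ be the trace of a $W^{1,p'}_{\rm loc}$ vector field on a hypersurface $\Sigma\subset U$. If $\int_\Sigma\cF'(h)Y=0$ for all smooth $h$ with small support, then $Y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Einstein metrics are analytic in harmonic coordinates \cite{dk}, so (i) is Nomizu's theorem \cite{no}.

For (ii), solve $\delta\cL_Zg=\delta k$ on a small ball, with $Z\in W^{1,p'}$. By \eqref{nat}, $\hat k:=k-\cL_Zg$ satisfies $\cP\hat k=0$, so it is analytic. By the usual prolongation of the Killing equation, the solutions of $\cL_Xg=t\hat k$ with constant $t$ correspond to the parallel sections $(X,dX^\flat,t)$ of an analytic connection. A local parallel section of such a connection extends to the ball. So if $k$ is pure gauge on part of the ball, it is pure gauge on all of it. By connectedness, $k$ is pure gauge near every point. Two local solutions differ by a Killing field, and the remaining claims follow from (i).

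For (iii), let $\Sigma$ divide a small ball into halves $\Delta^\pm$, and extend $Y$ to $X\in W^{1,p'}(\Delta^+)$. Put $k=\cL_Xg$ on $\Delta^+$ and $k=0$ on $\Delta^-$. By \eqref{b2}, $Lk=0$ weakly, so $k=\cL_Zg$ on the ball by (ii). Asymmetry forces $Z=0$ on $\Delta^-$ and $Z=X$ on $\Delta^+$. Comparing traces gives $Y=0$.
\end{proof}

We end with a version of the Lyusternik--Graves theorem with parameters.

\begin{lemma}\label{ift}
Let $F_s$, $s\in S$, be $C^1$ maps from the ball $\{|x|<\rho\}$ of a Banach space to a Banach space $\bY$, with $F_s(x)$ and $dF_s(x)$ continuous in $(s,x)$. Assume that every $y\in\bY$ has a preimage under $dF_s(0)$ of norm at most $c|y|$, and that
\[\|dF_s(x)-dF_s(0)\|\le\tfrac1{8c},\qquad |F_s(0)|<\tfrac\rho{4c}.\]
Then there is a continuous map $s\mapsto x_s$ with $F_s(x_s)=0$ and $|x_s|\le4c|F_s(0)|$, and $dF_s(x_s)$ is onto.
\end{lemma}

\begin{proof}
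Given a continuous map $s\mapsto y_s$, a partition of unity on $\{s:y_s\ne0\}$ yields a continuous $\xi_s$ with $|\xi_s|\le2c|y_s|$ and $|dF_s(0)\xi_s-y_s|\le\frac14|y_s|$. For $y_s=-F_s(x_s)$ this gives $|F_s(x_s+\xi_s)|\le\frac12|F_s(x_s)|$. Iterate, starting from $x_s=0$. Finally, a perturbation of $dF_s(0)$ of norm less than $1/c$ is still onto.
\end{proof}

\section{Flexibility of the constraint equations}\label{secC}

Let $m:=n-1\ge3$ and consider the hypersurface $\{y=0\}$ in coordinates $(x,y)\in\rz^m\times\rz$. Any metric can be written as
\begin{equation}\label{adm}
g=\beta_0^2\,dy^2+\gamma_{ab}(dx^a+\beta^ady)(dx^b+\beta^bdy).
\end{equation}
The Weingarten tensor is $W=-\frac1{2\beta_0}\gamma^{-1}(\pa_y\gamma-\cL_\beta\gamma)$. So the Cauchy data $(\gamma,W)$ can be prescribed freely by changing $\gamma$ and $\pa_y\gamma$ at $y=0$. We encode them by $u=(\sigma,\pi)$, where
\[\sigma^{ab}:=(\det\gamma)\,\gamma^{ab},\qquad \pi^{ab}:=\sqrt{\det\gamma}\,\big(W^{ab}-(\tr W)\gamma^{ab}\big),\]
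and define the constraint map, with values in $\rz^{1+m}$, by
\[\cC(u):=\Big(\det\gamma\,\big(\Scal^\gamma-(m-1)\lambda\big)+|\pi|^2_\gamma-\tfrac{(\tr_\gamma\pi)^2}{m-1},\ \ \pa_b\pi^{ab}+\Gamma^a_{bc}\pi^{bc}\Big).\]
The contracted Gauss and Codazzi equations say that
\begin{equation}\label{gc}
\cF(g)=A\,\cC(u),
\end{equation}
where $A$ is an invertible matrix which depends only on the value of $g$ at the point.

The variable $\sigma$, which is that of Landau and Lifshitz, makes $\cC$ semilinear. Indeed, the second-order parts of $\det\gamma\,\Scal^\gamma$ and of $-\pa_a\pa_b\sigma^{ab}$ are both $\det\gamma\,(\gamma^{ac}\gamma^{bd}-\gamma^{ab}\gamma^{cd})\pa_a\pa_b\gamma_{cd}$. Thus
\begin{equation}\label{semi}
\cC(u)=Pu+Q_\sigma(z)+c(\sigma),\qquad Pu:=(-\pa_a\pa_b\sigma^{ab},\,\pa_b\pi^{ab}),\quad z:=(\pa\sigma,\pi),
\end{equation}
where $Q_\sigma$ is a vector-valued quadratic form, and $Q_\sigma$ and $c(\sigma)$ depend smoothly on the value of $\sigma$.

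\subsection*{A right inverse with compact support}
Let $B\subset\rz^m$ be a compact convex set and $\theta\in C_c^\infty(\inn B)$ a function of integral $1$. The Bogovski\u\i\ operators $I^a$ are pseudodifferential operators of order $-1$ which preserve the property of being supported in $B$ and satisfy $\pa_aI^af=f-\theta\int f$, see \cite{cm}. For $f=(f^0,f^a)$ put $U^{ab}:=I^bf^a$ and $U^{abc}:=I^c(U^{ab}-U^{ba})$, and define $\cB f=(\sigma,\pi)$ by
\begin{equation}\label{bog}
\sigma^{ab}:=-\tfrac12(I^aI^b+I^bI^a)f^0,\qquad \pi^{ab}:=\tfrac12(U^{ab}+U^{ba})+\tfrac12\pa_c(U^{acb}+U^{bca}).
\end{equation}
Since $U^{bca}$ is skew in $b,c$, one finds $P\cB=\mathrm{Id}-\Pi$, where $\Pi$ has finite rank and takes values in $C_c^\infty(\inn B)$.

From now on $B$ is a closed ball. Let $C^\infty_B$ denote the smooth functions supported in $B$, and $\bY_B$ the elements of the Bessel potential space $H^{-1/2,p}(\rz^m;\rz^{1+m})$ supported in $B$. The space $C_c^\infty(\inn B)$ is dense in $\bY_B$. As $p>2m$, the maps
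\begin{equation}\label{cpt}
\cB:\bY_B\to C^1\times C^0\qquad\text{and}\qquad L^\infty(B)\hookrightarrow\bY_B
\end{equation}
are compact.

\subsection*{Oscillations}
Weak convergence refers below to the weak-$*$ topology of $L^\infty$.

\begin{lemma}\label{waves}
Let $u=(\sigma,\pi)$ be smooth data near $B$. There are surjective real-linear maps $\Lambda:\cz^m\to\rz^{1+m}$ depending smoothly on $x$ and, for real-valued $\chi\in C_B^\infty$ and $\cz^m$-valued $w\in C_B^\infty$, a sequence $u_j(\chi,w)=(\sigma_j,\pi_j)$ in $C^\infty_B$, linear in $(\chi,w)$, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item $\sigma_j\to0$ uniformly, while $z_j=(\pa\sigma_j,\pi_j)$ and $Pu_j$ are bounded and tend weakly to $0$.
\item For every continuous positive definite $\tilde\sigma$, the sequence $Q_{\tilde\sigma}(z_j)$ converges weakly to a smooth pointwise function $R_{\tilde\sigma}(\chi,w)$ of $x,\tilde\sigma,\chi,w$, and $R_\sigma(\chi,w)=\chi\Lambda w$.
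\end{enumerate}
The construction depends continuously on $u$.
\end{lemma}

\begin{proof}
For $1\le l\le m$, orthonormalize with respect to $\gamma$ two coordinate vector fields other than $\pa_l$. This is where we need $m\ge3$. If $e,e'$ is the result, set $\alpha_l:=(e\otimes e'+e'\otimes e)/\sqrt2$. This tensor is trace-free, has norm $1$, and satisfies $\alpha_l(dx^l,\cdot)=0$. For real $t_1,t_2$ we claim that
\[Q_\sigma(t_1\,dx^l\otimes\alpha_l,\ t_2\,\alpha_l)=\Big(t_2^2-\frac{|dx^l|^2}{4\det\gamma}\,t_1^2,\ \ \frac{t_1t_2}{2\det\gamma}\operatorname{grad}x^l\Big).\]
Indeed, this value of $\pa\sigma$ corresponds to $\pa_c\gamma_{ab}=-t_1(\det\gamma)^{-1}\delta_c^l(\alpha_l)_{ab}$, which gives the second component. For the first one, note that the same $1$-jet is realized, after a linear change of coordinates, by a metric $dt^2+\gamma_t$ with $\gamma_t$ translation invariant and of constant determinant. For such a metric $\pa_a\pa_b\sigma^{ab}=0$ and $\Scal=-\frac14|\dot\gamma_t|^2$.

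After rescaling $t_1$ we thus obtain real-linear maps $Z_l$ from $\cz$ to the pairs $(t_1\,dx^l\otimes\alpha_l,t_2\alpha_l)$ such that
\[Q_\sigma(Z_l\zeta)=\big(\operatorname{Re}\zeta^2,\ (\operatorname{Im}\zeta^2)\,v_l\big),\]
where $v_l$ is a positive multiple of $\operatorname{grad}x^l$. Consider
\[\sum_{l=1}^m Z_l(\chi+w_l)\cos(jx^l)+Z_l(i\chi-iw_l)\sin(jx^l).\]
Let $\pi_j$ be the second component of this sum. Let $\sigma_j$ be obtained from the first component by dropping the factor $dx^l$ and replacing $\cos$ by $j^{-1}\sin$ and $\sin$ by $-j^{-1}\cos$. Then $\sigma_j=O(1/j)$, and $z_j$ equals the above sum up to $O(1/j)$. Since $\alpha_l(dx^l,\cdot)\equiv0$, no derivative in $Pu_j$ falls on the trigonometric factors. This proves (i).

Products of different trigonometric factors tend weakly to $0$, and their squares tend to $\frac12$. As $(\chi+w_l)^2+(i\chi-iw_l)^2=4\chi w_l$, we get (ii) with $\Lambda w:=2\sum_l(\operatorname{Re}w_l,(\operatorname{Im}w_l)v_l)$.
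\end{proof}

The formal adjoint of $d\cC$ has the same principal part as $P^*$, which is overdetermined elliptic. The distributions in its kernel are therefore smooth. We say that $u$ is \emph{non-degenerate} if this kernel is trivial on $\inn B$.

\begin{prop}\label{fill}
Let $u_s$, $s\in S$, be a family of data near $B$ such that all $\cC(u_s)$ are supported in a fixed compact subset of $\inn B$. Let $S_0\subset S$ be closed, and assume that for $s$ near $S_0$ the data $u_s$ are non-degenerate and $\cC(u_s)=0$. Then there is a family $u'_s$ with $u'_s-u_s\in C_B^\infty$ and $\cC(u'_s)=0$, such that $u_s'=u_s$ for $s\in S_0$. Moreover, the linearization of $\cC$ at $u'_s$ maps $C_B^\infty$ onto $C_B^\infty$.
\end{prop}

\begin{proof}
Choose a continuous function $\mu:S\to[0,1]$ which vanishes on $S_0$ and equals $1$ outside the given neighborhood of $S_0$. Choose $\chi\in C_B^\infty$ positive on $\inn B$, and a family $w_s\in C_c^\infty(\inn B)$ with $\chi\Lambda_sw_s=-\cC(u_s)$ and $w_s=0$ whenever $\cC(u_s)=0$. Let $v$ and $w$ range over finite-dimensional subspaces of $C_c^\infty(\inn B)$, to be chosen below, and let $f\in\bY_B$. Write $\tilde u=(\tilde\sigma,\tilde\pi):=u_s+\cB f+v$. For small $(f,v,w)$ and large $j$ we define maps with values in $\bY_B$ by
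\begin{align*}
F_s^j(f,v,w)&:=\cC\big(\tilde u+\mu(s)\,u_j(\chi,w_s+w)\big),\\
F_s^\infty(f,v,w)&:=\cC(\tilde u)+\mu(s)^2R_{\tilde\sigma}(\chi,w_s+w).
\end{align*}
Here $u_j$ and $R$ are those associated with $u_s$. By construction $F_s^\infty(0)=0$.

By \eqref{semi}, $F^j_s=f+K^j_s$, where $K_s^j$ takes values in $L^\infty(B)$ and depends on $f$ only through $\Pi f$ and $\cB f\in C^1\times C^0$. As functions of these variables and of $(v,w)$, the maps $K_s^j$ are bounded together with two derivatives, uniformly in $j$ and $s$. By Lemma \ref{waves}, their values converge weakly to those of $K^\infty_s$ along any convergent sequence of variables and parameters. The compactness in \eqref{cpt} then shows that $F_s^j\to F_s^\infty$ uniformly on a fixed ball, and uniformly in $s$. The bound on the second derivatives implies that the first derivatives converge uniformly on a smaller ball.

The derivative of $F_s^\infty$ at $0$ with respect to $f$ is the identity plus a compact operator. Its range is therefore closed and of finite codimension. If $\mu(s)>0$, the derivative $w\mapsto\mu(s)^2\chi\Lambda_sw$ maps $C_c^\infty(\inn B)$ onto a dense subspace of $\bY_B$. If $\mu(s)=0$, so does $v\mapsto d\cC(v)$, by non-degeneracy and the Hahn--Banach theorem. Since surjectivity is an open condition and $S$ is compact, we can choose the finite-dimensional spaces so that $dF_s^\infty(0)$ is onto for all $s$, with a uniform bound.

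For large $j$, Lemma \ref{ift} now provides a continuous family of zeros of $F_s^j$, at which the differential is onto. The zero is $0$ for $s\in S_0$, since then $F_s^j(0)=0$. Let $u'_s$ be the corresponding data.

The equation reads $f=-K^j_s$, so $f\in L^p$. If $f\in W^{k,p}$, then $\cB f\in W^{k+2,p}\times W^{k+1,p}$, whence $K^j_s\in W^{k+1,p}$. Thus $f$ is smooth, and it depends continuously on $s$ in $C^\infty$. The same bootstrap shows that preimages of smooth functions under $dF_s^j$ are smooth, which gives the last assertion.
\end{proof}

We will also need an infinitesimal version.

\begin{lemma}\label{hess}
Assume $\cC(u)=0$ and let $\rho\in C_c^\infty(\inn B;\rz^{1+m})$. There are $\dot u_j\in C^\infty_B$ with $d\cC(\dot u_j)=0$ such that $\frac12d^2\cC(\dot u_j,\dot u_j)\to\rho$ weakly.
\end{lemma}

\begin{proof}
Take $u_j=u_j(\chi,w)$ with $\chi\Lambda w=\rho$. The sequence $d\cC(u_j)$ is bounded and tends weakly to $0$, so it tends to $0$ in $\bY_B$. The operator $d\cC\circ\cB$ is Fredholm on $\bY_B$. Hence, letting $v$ range over a suitable finite-dimensional subspace of $C_B^\infty$, the map $(f,v)\mapsto d\cC(\cB f+v)$ has closed range containing $d\cC(C^\infty_B)$. By the open mapping theorem, $d\cC(u_j)=d\cC(\cB f_j+v_j)$ with $(f_j,v_j)\to0$, and $f_j$ is smooth by the above bootstrap. Put $\dot u_j:=u_j-\cB f_j-v_j$. The correction tends to $0$ in $C^1\times C^0$, so by \eqref{semi} the Hessian differs from $Q_\sigma(z_j)$ by a term which tends uniformly to $0$.
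\end{proof}

\section{Attaching a handle}\label{secH}

\subsection*{The Einstein equation with a source}
Let $M$ be a closed connected manifold and $\Omega\subset M$ an open set. Let $\bX$ be the space of pairs $(h,\tau)$, where $h\in W^{2,p}(M)$ is a symmetric $2$-tensor and $\tau\in L^p(\Omega)$ is a symmetric contravariant tensor density, extended by $0$. Let $\bY:=L^p(M)\times W^{1,p'}(\Omega;TM)^*$. Given a metric $g\in W^{2,p}$, put $g':=g+h$ and $T:=1_\Omega\cG(g)+\tau$, and define
\[F_g(h,\tau):=\Big(\cG(g')+(\cL_{\delta_gh}\,g')^\sharp-T,\ \ X\mapsto\int_\Omega T\cdot\cL_Xg'\Big)\in\bY,\]
where $\sharp$ refers to $g'$. For small $h$ this is a smooth function of $(g,h,\tau)$, with bounds on its derivatives independent of $\Omega$.

\begin{lemma}\label{zero}
If $F_g(h,\tau)=0$, then $\cL_{\delta_gh}\,g'=0$ and $\cG(g')=T$. On an open set disjoint from $\Omega$ where $g$ is smooth, $g'$ is a smooth Einstein metric. If $g$ varies continuously in $C^\infty$ on this set and $h$ varies continuously in $W^{2,p}$, then $h$ varies continuously in $C^\infty$ there.
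\end{lemma}

\begin{proof}
Pair the first component with $\cL_Xg'$ for $X=\delta_gh$. The term $\cG(g')$ contributes nothing by \eqref{b1}, and $T$ contributes nothing because the second component vanishes. So $\|\cL_Xg'\|_{L^2}=0$. Where $T=0$, the first component is a quasilinear system for $h$ whose symbol is close to that of $\cP$. The remaining claims are interior elliptic regularity.
\end{proof}

The dual of $\bY$ consists of pairs $(k,X)\in L^{p'}(M)\times W^{1,p'}(\Omega)$. For smooth $g$, the differential $dF$ of $F_g$ at $0$ satisfies
\begin{equation}\label{adj}
\begin{split}
\langle dF(h,\tau),(k,X)\rangle&=\int_\Omega\tau\cdot(\cL_Xg-k)+\mu_{k,X}(h),\\
\mu_{k,X}(h)&:=\int_M\cP h\cdot k+\int_\Omega\cG(g)\cdot\cL_Xh.
\end{split}
\end{equation}

A \emph{handle of index $l$} attached to a domain $N$ is given by coordinates $(x,y)\in\rz^l\times\rz^{n-l}$ on a set $\{|x|<2,\ |y|_\infty<2\}$ in which $N=\{|x|\ge1\}$. Its \emph{core} is $D:=\{|x|\le1,\ y=0\}$. We always assume $l\le n-1$.

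\begin{lemma}\label{gauge}
Let $g$ be a smooth metric on $M$ without Killing fields, which is Einstein near a domain $N$. Let $\Omega=M\setminus(N\cup D)$, where $D$ is empty or the core of a handle, and assume $\cG(g)=0$ on $D$ if $l=n-1$. Suppose that $k=\cL_Xg$ on $\Omega$ and that $\mu_{k,X}(\cL_Zg)=0$ for all smooth $Z$. Then $\delta k=0$, so $\cP$ can be replaced by $L$ in \eqref{adj}.
\end{lemma}

\begin{proof}
If $l\le n-2$, then $D$ has zero $(n-1)$-dimensional measure, so $X\in W^{1,p'}(M\setminus N)$. If $l=n-1$, let $Y$ be the jump of $X$ across $D$. By \eqref{b2},
\begin{equation}\label{jump}
\int_MLh\cdot k+\int_\Omega\cG(g)\cdot\cL_Xh=\int_NLh\cdot k+\int_{\pa(M\setminus N)}\cF'(h)X+\int_D\cF'(h)Y,
\end{equation}
the last term being present only for $l=n-1$. Take $h=\cL_Zg$. Then $Lh=\cL_Z\cG(g)$ vanishes near $N$. For $l=n-1$ we have $G=0$ on $D$, so $\cF'(h)=2(\nabla_ZG)(\nu,\cdot)\,dv$ there. This vanishes too: tangential derivatives of $G$ are zero on $D$, and therefore $(\nabla_\nu G)(\nu,\cdot)=0$ by the Bianchi identity.

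The hypothesis thus reduces to $\int_M\langle\cL_{\delta h}g,k\rangle\,dv=0$ for all $h=\cL_Zg$. As there are no Killing fields, $Z\mapsto\delta\cL_Zg$ is an isomorphism of smooth vector fields. Hence $\delta k=0$.
\end{proof}

\subsection*{Extension along the core}

\begin{prop}\label{handle}
Let $V$ be as in Theorem \ref{main}, $N\subset V$ any domain, and $D$ the core of a handle. Let $g_s$, $s\in S$, be a family of metrics on $V$ which are Einstein and asymmetric near $N$. Assume that for $s$ near a closed set $S_0\subset S$ they are Einstein and asymmetric near $N\cup D$. Then there is a family $g'_s$ which is Einstein near $N\cup D$, equal to $g_s$ for $s\in S_0$, and arbitrarily close to $g_s$ in $C^\infty(N)$.
\end{prop}

\begin{proof}
We enlarge $N$ slightly, so that it suffices to work in the interior of $N$ and of a thin handle. We replace $V$ by the double $M$ of a large connected domain, and extend the family to $M$. On a fixed small ball away from $N\cup D$ we replace all $g_s$ by one metric without Killing fields. Then no $g_s$ has a Killing field on $M$. These changes are harmless, since at the end we multiply $g'_s-g_s$ by a cut-off function equal to $1$ near the original set $N\cup D$.

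\subsubsection*{Step 1: The constraints}
This step is only needed for $l=n-1$. Choose a closed ball $B\subset\inn D$ so large that all $g_s$ are Einstein and asymmetric near $D\setminus\inn B$. By Lemma \ref{uc}(iii) and \eqref{gc}, the Cauchy data $u_s$ of $g_s$ are non-degenerate for $s$ near $S_0$. Let $u'_s$ be given by Proposition \ref{fill}.

In \eqref{adm} we add to $\gamma$ a term $\psi(y)(\gamma_0+y\gamma_1+y^2\gamma_2)$, where $\psi$ is a cut-off function equal to $1$ near $0$ and the $\gamma_i$ depend only on $x$. We choose $\gamma_0,\gamma_1$ so that the Cauchy data become $u'_s$. The tangential Ricci tensor is $-\frac12\beta_0^{-2}\pa_y^2\gamma$ plus terms not involving $\pa_y^2\gamma$, so we can choose $\gamma_2$ such that $\Ric-\lambda g$ vanishes on $TD$. The $\gamma_i$ are supported in $B$ and vanish for $s\in S_0$. If $\psi$ has small support, we obtain a family of metrics, which we again call $g_s$. Together with the constraints, the tangential equations give $\cG(g_s)=0$ on $D$.

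\subsubsection*{Step 2: The limit operator has no cokernel}
Fix $g=g_s$ and let $\Omega=M\setminus(N\cup D)$. Suppose that $k=\cL_Xg$ on $\Omega$ and $\mu_{k,X}=0$. We claim that $(k,X)=0$.

By Lemma \ref{gauge}, $\delta k=0$ and both sides of \eqref{jump} vanish for all $h$. If $l=n-1$, taking $h$ supported near $\inn D$ gives $\int_D\cF'(h)Y=0$. Hence $Y=0$ on $B$ by the surjectivity in Proposition \ref{fill}, and $Y=0$ on $D\setminus B$ by Lemma \ref{uc}(iii). So in all cases $X\in W^{1,p'}(M\setminus N)$.

Taking $h$ supported near $N$ shows that $Lk=0$ there. Every component of $N$ has non-empty boundary, and $k$ is pure gauge outside $N$. By Lemma \ref{uc}(ii) and asymmetry, $X$ extends to a vector field on $M$ with $k=\cL_Xg$. Now $\delta\cL_Xg=0$, so $X$ is smooth and Killing. Thus $X=0$ and $k=0$.

\subsubsection*{Step 3: A uniform estimate}
For small $\e>0$ put
\[N_\e:=N\cup\{|x|\le1,\ |y|_\infty\le\e\},\qquad\Omega_\e:=M\setminus N_\e.\]
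The set $\Omega_\e$ is the union of $\Omega_{1/2}$ and of the convex sets $\{|x|<1,\ |y|_\infty<1,\ \pm y_a>\e\}$. Each of the latter is mapped onto its limit for $\e=0$ by an affine map close to the identity. Therefore \eqref{korn}, Rellich's theorem and the trace inequality hold on these sets uniformly in $\e$.

Let $dF$ refer to $g_s$ and $\Omega_\e$. We claim that for all $s$ and all small $\e$,
\begin{equation}\label{unif}
\|k\|_{L^{p'}(M)}+\|X\|_{W^{1,p'}(\Omega_\e)}\le c\,\|dF^*(k,X)\|.
\end{equation}
Otherwise there are $\e_j\to0$, $s_j\to s$ and $(k_j,X_j)$ of norm $1$ with $dF^*(k_j,X_j)\to0$. The functionals $h\mapsto\int_{\Omega_{\e_j}}\cG(g_{s_j})\cdot\cL_{X_j}h$ are bounded in $W^{-1,p'}(M)$, so a subsequence converges in $W^{-2,p'}(M)$. By \eqref{adj} and the ellipticity of $\cP$, a further subsequence of $k_j$ converges strongly in $L^{p'}(M)$ to some $k$. We may also assume that $X_j$ converges weakly, on each fixed $\Omega_\e$, to some $X\in W^{1,p'}(\Omega)$.

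Since the measure of $N_\e\setminus N$ tends to $0$, we can pass to the limit in \eqref{adj}, and Step 2 gives $(k,X)=0$. Then $\cL_{X_j}g_{s_j}$ tends to $0$ in $L^{p'}(\Omega_{\e_j})$ by \eqref{adj}, and so does $X_j$ by Rellich's theorem. Korn's inequality now contradicts the normalization. This proves \eqref{unif}. By duality, $dF$ is onto with a bound independent of $s$ and $\e$.

\subsubsection*{Step 4: Solving the equation}
By \eqref{b1}, for $\Omega_\e$ we have
\[F_{g_s}(0,0)=\Big(1_{N_\e}\cG(g_s),\ \ X\mapsto\int_{\pa\Omega_\e}\cF(g_s)X\Big).\]
The first component tends to $0$ in $L^p$ as $\e\to0$. In the second one only the boundary of the handle contributes. Its area tends to $0$ if $l\le n-2$, and on it $\cG(g_s)=O(\e)$ if $l=n-1$. By the trace and H\"older inequalities, $F_{g_s}(0,0)\to0$ uniformly in $s$. Moreover $F_{g_s}(0,0)=0$ for $s\in S_0$ and small $\e$.

Lemma \ref{ift} gives a continuous family of zeros $(h_s,\tau_s)$ which vanishes on $S_0$ and is as small as we wish. By Lemma \ref{zero}, $g_s+h_s$ is a family of smooth Einstein metrics on $\inn N_\e$, and $h_s\to0$ in $C^\infty(\inn N)$ as $\e\to0$.
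\end{proof}

\section{Removing local symmetries}\label{secK}

Local Killing fields are a real obstruction to the implicit function theorem. The following example was singled out in \cite[Remark 2.6]{an} for this reason.

\begin{example}\label{kasner}
At the flat metric on $T^{n-1}\times[0,1]$, every tensor $h=2y\sum a_i\,dx_i^2$ solves the linearized equation $Lh=0$. If $h$ is tangent to a smooth curve of Ricci-flat metrics, then integrating the scalar constraint over $\{y=0\}$ to second order gives $\sum a_i^2=(\sum a_i)^2$. Conversely, the Kasner metrics $dy^2+\sum(1+ty)^{2a_i}dx_i^2$, with $\sum a_i=\sum a_i^2=1$, are Ricci-flat. So the vectors tangent to curves of solutions do not form a linear space.
\end{example}

The goal of this section is to show that such singularities can always be avoided.

\begin{prop}\label{asym}
Let $V$ be as in Theorem \ref{main}, $N\subset V$ any domain, and $S$ a compact manifold, possibly with boundary. Let $g_s$, $s\in S$, be a family of metrics on $V$ which are Einstein near $N$. Let $S_1\subset S_2\subset S$, with $S_1$ compact and $S_2$ open. Then there is an arbitrarily close family $g'_s$ which is Einstein near $N$, equal to $g_s$ for $s\notin S_2$, and asymmetric near $N$ for $s\in S_1$.
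\end{prop}

We may treat the components of $N$ one at a time, so let $N$ be connected. Enlarge $N$ by a thin collar and remove a small open ball $\Omega_1$ from the interior of this collar. We obtain a connected domain $N'$ near which all $g_s$ are Einstein. As in the proof of Proposition \ref{handle}, we replace $V$ by a closed connected manifold $M$ on which the $g_s$ have no Killing fields. Throughout this section $F_g$ refers to $\Omega:=M\setminus N'$. Note that $F_g(0,0)=0$ whenever $g$ is Einstein on $N'$.

The purpose of the hole $\Omega_1$ is the following.

\begin{lemma}\label{reg}
Let $g\in W^{2,p}$ be smooth on $\inn N'$, and let $(h,\tau)$ be a zero of $F_g$ at which the differential is onto. If $g'=g+h$ has no Killing field on $M$, then $g'$ is asymmetric on $\inn N'$.
\end{lemma}

\begin{proof}
By Lemma \ref{zero}, $\delta_gh=0$ and $T=\cG(g')$. Let $\Delta$ be a ball slightly larger than $\Omega_1$. If $g'$ is not asymmetric, then by Lemma \ref{uc}(i) it has a Killing field $Y\ne0$ on a simply connected shell around $\pa\Delta$. Extend $Y$ smoothly over $\Delta$. For $Z\in W^{1,2}(M)$, consider the discontinuous field $X:=1_\Delta Y-Z$ and the tensor $k:=\cL_Xg'$, computed separately on $\Delta$ and on $M\setminus\Delta$. By the Lax--Milgram theorem we can choose $Z$ so that $\delta_{g'}k=0$.

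Pair $(k,X|_\Omega)$ with the differential of $F_g$ at $(h,\tau)$ in a smooth direction $(\dot h,\dot\tau)$. The terms with $\dot\tau$ cancel, and the gauge term vanishes because $\delta_{g'}k=0$. By \eqref{b2} for $g'$, what remains is $\int_{\pa\Delta}\cF'(\dot h)Y$. In computing this integral we may assume that $\dot h$ is supported in the shell. It then vanishes by \eqref{b2}, since $\cG(g')=0$ and $\cL_Yg'=0$ there.

Surjectivity now gives $k=0$ and $X|_\Omega=0$. So $X$ is a Killing field on each of the connected sets $\Delta$ and $M\setminus\Delta$, and vanishes on an open subset of each. Hence $X=0$; this also holds for $W^{2,p}$ metrics, since the prolonged Killing equation is a linear ODE with integrable coefficients along almost every line. But $X$ jumps by $Y$ across $\pa\Delta$, and a non-zero Killing field cannot vanish on a hypersurface.
\end{proof}

\subsection*{The quadratic obstruction}
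Fix a member $g$ of the family and let $dF$ be the differential of $F_g$ at $0$. The operator $\tau\mapsto(X\mapsto\int_\Omega\tau\cdot\cL_Xg)$ has a right inverse modulo compact operators. It is obtained by applying the second formula in \eqref{bog}, in dimension $n$, on coordinate balls and half-balls and using a partition of unity. Together with a parametrix of $\cP$, this gives a right inverse of $dF$ modulo compact operators. Hence $dF$ has closed range of finite codimension $d$, and its kernel $\bE$ is complemented.

Let $\ell_1,\dots,\ell_d$ be a basis of $\ker dF^*$ and define $H:\bE\times\bE\to\rz^d$ by
\[H(e,e'):=\big(\tfrac12\ell_a(d^2F_g(e,e'))\big)_{1\le a\le d}.\]

\begin{lemma}\label{indef}
For any $b_1,\dots,b_J\in\rz^d$ and $\eta>0$ there are $e_1,\dots,e_J\in\bE$ such that $|H(e_i,e_j)-\delta_{ij}b_i|<\eta$ for all $i,j$.
\end{lemma}

\begin{proof}
The proof has four parts.

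\subsubsection*{The cokernel as a cycle}
Let $\ell=(k,X)\in\ker dF^*$. By \eqref{adj} and Lemma \ref{gauge}, $k=\cL_Xg$ on $\Omega$, $\delta k=0$, and $Lk=0$ near $N'$. So $k$ is smooth near $N'$, and by Lemma \ref{uc}(ii) the field $X$ can be continued along paths in $N'$.

Let $N''$ be $N'$ with a collar removed. Then $X$ extends to $M\setminus N''$. Triangulate $N''$ and consider the dual graph, with one extra vertex representing $M\setminus N''$. Choose a spanning tree and continue $X$ along it to every $n$-simplex. Let $K\subset\inn N'$ be the union of the closed $(n-1)$-faces not crossed by the tree. Every component of $M\setminus K$ meets $\Omega$, and $k=\cL_Xg$ on $M\setminus K$.

The jump $Y_\ell$ of $X$ across a face of $K$ is the restriction of a local Killing field, and it depends linearly on $\ell$. If all jumps vanish, then $X\in W^{1,p'}(M)$ and $\delta\cL_Xg=0$, so $\ell=0$. Finally, \eqref{b2} turns the equation $\mu_{k,X}=0$ into
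\begin{equation}\label{cyc}
\int_K\cF'(h)Y_\ell=0\qquad\text{for all smooth }h.
\end{equation}

\subsubsection*{The Hessian as a flux}
Let $\tilde H_\ell$ be the continuous symmetric bilinear form on $W^{2,p}(M)$ such that $\tilde H_\ell(h,h)$ is the coefficient of $t^2$ in
\begin{equation}\label{flux}
\int_{M\setminus K}\cG(g+th)\cdot\cL_X(g+th)=\int_K\cF(g+th)Y_\ell .
\end{equation}
The equality holds by \eqref{b1} when $h$ is smooth on $\inn N'$. Put $\tilde H:=(\tilde H_{\ell_a})_a$.

Let $e=(h,\tau)\in\bE$. Pairing $dF(e)=0$ with $(\cL_{\delta h}g,\delta h)$ and using \eqref{b2} gives $\cL_{\delta h}g=0$. Hence $\delta h=0$ and $\tau=Lh$, and $h$ is smooth on $\inn N'$. With $T_t:=\cG(g)+tLh$, which is supported in $\overline\Omega$, we get
\[\ell(F_g(te))=\int_M\cG(g+th)\cdot k+t\int_MT_t\cdot\cL_Xh.\]
This differs from the left-hand side of \eqref{flux} by $O(t^3)$, so $H(e,e)=\tilde H(h,h)$.

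Let $\bE^+\subset W^{2,p}(M)$ be the sum of three spaces: the first components of the elements of $\bE$, the tensors $\cL_Zg$ with $Z$ smooth, and the smooth tensors vanishing near $K$. We claim that the last two lie in the radical of $\tilde H$ on $\bE^+$. For the third this is clear from \eqref{flux}. For the second, note that $Lh=0$ near $K$ for every $h\in\bE^+$. Differentiating \eqref{nat} then gives $d^2\cG(h,\cL_Zg)=-L(\cL_Zh)$ near $K$. Therefore $d^2\cF(h,\cL_Zg)=-\cF'(\cL_Zh)$ on $K$, and the claim follows from \eqref{cyc}. It thus suffices to find the required vectors for $\tilde H$ in the closure of $\bE^+$.

\subsubsection*{Linear approximation}
Let $h$ be a smooth tensor with $\cF'(h)=0$ on $K$, supported in a small ball which is divided into two halves by a face of $K$. We show that $h$ lies in the closure of $\bE^+$.

Let $\mu$ be a continuous functional on $W^{2,p}(M)$ annihilating $\bE^+$. Since $dF$ has closed range, \eqref{adj} shows that $\mu=\mu_{k',X'}$ for some pair with $k'=\cL_{X'}g$ on $\Omega$. By Lemma \ref{gauge} we may replace $\cP$ by $L$ in $\mu$. As $\mu$ is supported in $K$, we have $Lk'=0$ on $U\setminus K$, where $U$ is a neighborhood of $N'$ on which $g$ is Einstein. Every component of $U\setminus K$ meets $\Omega$. So by Lemma \ref{uc}(ii), $k'$ is pure gauge on each half of the ball, and the vector fields belong to $W^{1,p'}$ by Korn's inequality. If $Y'$ is their jump, \eqref{b2} gives $\mu(h)=\int_K\cF'(h)Y'=0$. The Hahn--Banach theorem proves the assertion.

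\subsubsection*{Conclusion}
In the interior of each face $f$ of $K$ choose small disjoint closed balls $B_{f,1},\dots,B_{f,J}$. If $Y_\ell$ vanishes on $B_{f,i}$, it vanishes on $f$, being the restriction of a Killing field. So for each $i$, the restrictions of $Y_{\ell_1},\dots,Y_{\ell_d}$ to $\bigcup_fB_{f,i}$ are linearly independent. With $A$ as in \eqref{gc}, we can therefore choose $\rho_i\in C_c^\infty(\bigcup_f\inn B_{f,i})$ such that $\big(\int_K(A\rho_i)Y_{\ell_a}\big)_a=b_i$.

Apply Lemma \ref{hess} to $\rho_i$ on each of these balls. Using \eqref{adm}, realize the resulting variation $\dot u$ of the Cauchy data by a smooth tensor $h_i$ supported near $\bigcup_f B_{f,i}$, in such a way that the $h_i$ have disjoint supports. Then $\cF'(h_i)=0$ on $K$, so $h_i$ lies in the closure of $\bE^+$, and $\tilde H(h_i,h_j)=0$ for $i\neq j$. Finally, \eqref{gc}, \eqref{cyc} and $d\cC(\dot u)=0$ give
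\[\tilde H_\ell(h_i,h_i)=\int_K\big(\tfrac12A\,d^2\cC(\dot u,\dot u)\big)Y_\ell .\]
By Lemma \ref{hess}, $\tilde H(h_i,h_i)$ can be made as close to $b_i$ as we wish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{asym}]
Let $r=\dim S$. Call a family \emph{admissible} if it is continuous in $W^{2,p}(M)$ and in $C^\infty(\inn N')$, and Einstein on $N'$. We first prove a local statement.

\emph{Claim.} Each member $g$ of the given family has a neighborhood $\mathcal O$ in $W^{2,p}$ with the following property. Let $\hat g_s$ be an admissible family, and $t\ge0$ a sufficiently small continuous function on $S$ such that $\hat g_s\in\mathcal O$ on the support of $t$. Then there is an admissible family $\hat g_s+h_s$ with $\|h_s\|_{W^{2,p}}\le c\,t(s)$ which is asymmetric on $\inn N'$ whenever $t(s)>0$.

Write $\bX=\bE\oplus\bX_1$, and choose a projection of $\bY$ onto the range of $dF$. For $\hat g$ near $g$ and small $e\in\bE$, the implicit function theorem gives a unique small $\xi=\xi(\hat g,e)\in\bX_1$ for which the projection of $F_{\hat g}(e+\xi)$ vanishes. Put
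\[\kappa_{\hat g}(e):=\big(\ell_a(F_{\hat g}(e+\xi))\big)_a\in\rz^d .\]
This is a smooth function of $(\hat g,e)$. Its zeros correspond to zeros of $F_{\hat g}$, and where $d\kappa_{\hat g}$ is onto, so is $dF_{\hat g}$. We have $d\kappa_g(0)=0$ and $\frac12d^2\kappa_g(0)=H$. If $\hat g$ is Einstein on $N'$, then $\xi(\hat g,0)=0$ and $\kappa_{\hat g}(0)=0$.

Fix $J>r+2d^2$. By Lemma \ref{indef} there are vectors $e^\pm_{ia}\in\bE$, for $1\le i\le J$ and $1\le a\le d$, which are almost orthogonal for $H$, and such that $H(e^\pm_{ia},e^\pm_{ia})$ is almost $\pm$ the $a$-th basis vector of $\rz^d$. For a unit vector $\theta\in\rz^J$ and $v\in\rz^d$ put
\[e(\theta,v):=\sum_{i,a}\theta_i\Big(\big(1+\tfrac{v_a}4\big)e^+_{ia}+\big(1-\tfrac{v_a}4\big)e^-_{ia}\Big).\]
Since $(1+\frac{v_a}4)^2-(1-\frac{v_a}4)^2=v_a$, we can arrange that $v\mapsto H(e(\theta,v),e(\theta,v))$ is as close to the identity in $C^1(\{|v|\le1\})$ as we wish, uniformly in $\theta$.

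To control the linear term of $\kappa_{\hat g_s}$, consider over the $r$-manifold $\{t>0\}$ the linear maps
\[A_s:\rz^J\to\rz^{2d^2},\qquad A_s\theta:=\Big(d\kappa_{\hat g_s}(0)\sum_i\theta_ie^\pm_{ia}\Big)_{a,\pm}.\]
The non-surjective linear maps have codimension $J-2d^2+1>r$. So for any $\eta>0$ we can approximate $A_s$, within $\eta\,t(s)$, by a continuous family of surjective maps. Their kernels form a vector bundle of rank greater than $r$, which has a unit section $\theta_s$. Thus $|A_s\theta_s|\le\eta\,t(s)$.

By Taylor's formula, if $\eta$, $t$ and $\mathcal O$ are small, the map
\[v\mapsto t(s)^{-2}\kappa_{\hat g_s}\big(t(s)\,e(\theta_s,v)\big)\]
is $C^1$-close to the identity on the unit ball. It has a unique zero $v_s$, which is non-degenerate and continuous in $s$. Set $e_s:=t(s)e(\theta_s,v_s)$. Then $(h_s,\tau_s):=e_s+\xi(\hat g_s,e_s)$ is a zero of $F_{\hat g_s}$ with surjective differential. It is $O(t(s))$, so it extends continuously by $0$ to all of $S$. For small $\mathcal O$ and $t$ the metrics $\hat g_s+h_s$ have no Killing fields on $M$, and the claim follows from Lemmata \ref{zero} and \ref{reg}.

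Now cover $S_1$ by finitely many compact sets, each having a compact neighborhood in $S_2$ on which $g_s$ lies in one of the sets $\mathcal O$. Apply the claim to these sets in turn. We choose each perturbation so small that the claim remains applicable to the later sets, and that asymmetry is preserved on the earlier ones; this is possible by Lemmata \ref{zero} and \ref{uc}(i). Finally, multiply the total perturbation by a cut-off function supported in $\inn N'$ and equal to $1$ near $N$.
\end{proof}

\section{The $h$-principle for Einstein metrics}\label{secM}

Let $V$ and $N$ be as in Theorem \ref{main}. There is an exhaustion $N=N_0\subset N_1\subset\cdots$ of $V$ by domains, such that $N_{j+1}$ is obtained from $N_j$ by attaching a collar and at most one handle of index at most $n-1$. To see this, first exhaust $V$ by domains whose complements have no relatively compact component. Every component of the cobordism between two consecutive ones meets the outer boundary, so its $n$-handles can be cancelled \cite[Theorem 8.1]{mil}.

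Let $D_j$ be the core of the handle attached to $N_j$, or the empty set. Given a neighborhood $U$ of $N_j\cup D_j$, there is an isotopy $\phi_t$ of $V$, starting at the identity, with
\begin{equation}\label{iso}
\phi_t=\mathrm{id}\ \text{near }N_j,\qquad\phi_t(N_{j+1})\subset N_{j+1},\qquad\phi_1(N_{j+1})\subset U.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $g_s$ is Einstein near $N_j$ for all $s$, and on $V$ for $|s|=1$. We construct a family which is Einstein near $N_{j+1}$, unchanged for $|s|=1$, and arbitrarily close to $g_s$ in $C^\infty(N_j)$.

Replace $g_s$ by $g_{s/\max(a,|s|)}$, with $a<1$ close to $1$. Then $g_s$ is Einstein on $V$ for $|s|\ge a$. Choose $a<a_1<a_2<a_3<1$ and perform the following steps. (If $r=0$, the first one is void.)
\begin{enumerate}
\item Apply Proposition \ref{asym} to $N_{j+1}$ over $\{a\le|s|\le1\}$, with $S_1=\{a_1\le|s|\le a_3\}$ and $S_2=\{a<|s|<1\}$.
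\item Apply it to $N_j$ over $\DD^r$, with $S_1=\{|s|\le a_1\}$ and $S_2=\{|s|<a_2\}$, using a perturbation so small that asymmetry near $N_j$ persists for $a_1\le|s|\le a_2$.
\item The metrics are now Einstein and asymmetric near $N_j$ for $|s|\le a_3$, and near $N_{j+1}$ for $a_2\le|s|\le a_3$. If $D_j\ne\emptyset$, apply Proposition \ref{handle} over $\{|s|\le a_3\}$, with $S_0=\{|s|=a_3\}$.
\end{enumerate}
The resulting family is Einstein on a neighborhood $U$ of $N_j\cup D_j$ for all $s$, and near $N_{j+1}$ for $|s|\ge a_3$. Pull it back by $\phi_{t(s)}$, where $\phi_t$ is as in \eqref{iso}, $t(s)=1$ for $|s|\le a_3$ and $t(s)=0$ for $|s|=1$. This gives the required family.

We repeat the construction for $j=0,1,2,\dots$, making the $j$-th change small in $C^{k+j}(N_j)$, where $k$ is the desired order of approximation. If the changes decrease fast enough, the families converge in $C^\infty$ on compact sets, uniformly in $s$, and the limit is positive definite. It is a continuous family of Einstein metrics on $V$ with the stated properties.
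\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Part (i) is the case $r=0$. For (ii) take $N=\emptyset$. The space of all metrics is convex, so any family of Einstein metrics over $\pa\DD^r$ extends to a family of metrics over $\DD^r$, and the theorem makes this extension Einstein. For (iii), an isotopy pushing $X$ into its interior along a collar provides a homotopy inverse to the restriction of Einstein metrics from $X$ to $\inn X$.
\end{proof}

\section{The $h$-principle for parallel spinors}\label{secS}

Let now $n\in\{4,8\}$. All forms are $\rz^3$-valued if $n=4$. A section $\Theta$ of $\cA$ determines a metric, and hence a splitting $\omega=\omega^++\omega^-$ of forms of degree $n/2$ into self-dual and anti-self-dual parts.

The tangent space at $\Theta$ to the fiber of $\cA$ contains all anti-self-dual forms. They are obtained by letting the trace-free symmetric endomorphisms act on $\Theta$ (for $n=8$ see \cite[Section 10.5]{joy}). The normal space therefore consists of self-dual forms. Writing the fiber as a graph over its tangent space, we get a smooth fiberwise map $R$ from small anti-self-dual forms to self-dual forms such that
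\begin{equation}\label{graph}
\Theta+\vartheta+R(\vartheta)\in\cA,\qquad R(\vartheta)=O(|\vartheta|^2).
\end{equation}
By homogeneity, the bounds on $R$ are universal. This description underlies Joyce's construction of compact $\Spin(7)$-manifolds. It reduces our problem to the operator $\beta\mapsto(d\beta)^+$, which has surjective symbol.

\begin{lemma}\label{dplus}
Let $U\subset V$ be a domain and $g_s$ a family of metrics. There are bounded operators $G_s:W^{1,p}(U)\to W^{2,p}(U)$, depending continuously on $s$, such that $(dG_sf)^+=f$ and $d^*G_sf=0$ for every self-dual form $f$.
\end{lemma}

\begin{proof}
Embed $U$ in a closed connected oriented manifold, and extend the metrics. Extend $f$ by a linear extension operator and take the self-dual part. Let $\psi\ge0$ be a non-zero bump function supported outside $U$. By unique continuation, $\int\psi\langle\cdot,\cdot\rangle\,dv$ is positive definite on the self-dual harmonic forms. So we can make $f$ orthogonal to all of them by subtracting $\psi$ times one of them. Then $G_sf:=2d^*\Delta^{-1}f$ has the required properties by Hodge theory. Continuity in $s$ holds because the spaces of harmonic forms have constant dimension.
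\end{proof}

\begin{prop}\label{spinrel}
Let $V$ and $N$ be as in Theorem \ref{spin}. Let $\Theta_s$ be a family of sections of $\cA$ and $\alpha_s$ a family of closed forms, $s\in\DD^r$. Assume that $\Theta_s=\alpha_s$ near $N$ for all $s$, and on $V$ for $|s|=1$. Then $\Theta_s$ is homotopic, relative to $\pa\DD^r$, to a family of closed sections which is arbitrarily close to $\Theta_s$ in $C^\infty(N)$. If all $\alpha_s$ represent the same class, so do these closed sections.
\end{prop}

\begin{proof}
We use the exhaustion $N_j$ from Section \ref{secM}. Suppose that $\Theta_s=\alpha_s$ near $N_j$, and write $D=D_j$. After reparametrizing as before, $\Theta_s=\alpha_s$ on $V$ for $|s|$ close to $1$. We will deform $\Theta_s$, and change $\alpha_s$ by exact forms, until they agree near $N_{j+1}$. All changes will be trivial for $|s|=1$ and arbitrarily small in $C^\infty(N_j)$.

\subsubsection*{Solution along the core}
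The form $\Theta_s-\alpha_s$ vanishes near $N_j$ and for $|s|$ close to $1$. We apply to it the parametric relative holonomic approximation theorem \cite[Theorem 3.1.2 and Section 4.7]{em}, which is available since $D$ has positive codimension. It gives a family of isotopies moving $D$ to discs $D^s$, and a family of forms $\beta_s$, such that $\alpha_s+d\beta_s$ is arbitrarily $C^0$-close to $\Theta_s$ near $D^s$. Both families are trivial near $N_j$ and for $|s|$ close to $1$. Replace $\alpha_s$ by $\alpha_s+d\beta_s$.

Let $y_s$ be a family of functions vanishing on $D^s$, whose differentials $\xi=dy_s$ have norm $1$ there. The map $\beta\mapsto(\xi\wedge\beta)^+$ is an isomorphism from the forms of degree $n/2-1$ on $\xi^\perp$ onto the self-dual forms, with a universal bound. So at each point of $D^s$ there is a unique small such $\beta$ for which
\[\omega:=\alpha_s-\Theta_s+\xi\wedge\beta\qquad\text{satisfies}\qquad\omega^+=R(\omega^-).\]
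It depends smoothly on the point and vanishes where $\alpha_s=\Theta_s$. Extend $\beta$ off $D^s$ and add $d(y_s\beta)$ to $\alpha_s$. Extend $\omega^-$ to a small anti-self-dual form $\vartheta$ supported near $D^s$, and deform $\Theta_s$ to $\Theta_s+\vartheta+R(\vartheta)$. These changes can be made trivial near $N_j$ and for $|s|$ close to $1$. Now $\Theta_s=\alpha_s$ at all points of $D^s$. Pulling back by the isotopies, we may assume that $D^s=D$.

\subsubsection*{Solution near the core}
Fix a domain $U$ containing $N_j\cup D$ in its interior. Let $\chi_\e$ be a cut-off function equal to $1$ within distance $\e$ of $D$ and to $0$ beyond distance $2\e$, with $|d\chi_\e|=O(1/\e)$. Put $e:=\chi_\e(\alpha_s-\Theta_s)$. Since $\alpha_s-\Theta_s$ vanishes on $D$, the form $e$ is bounded in $C^1$ and supported in a set of measure $O(\e)$. Hence $e\to0$ in $W^{1,p}(U)$ as $\e\to0$.

For small $\e$, the contraction principle gives a unique small self-dual $f\in W^{1,p}(U)$ with
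\[f=R\big((e+dG_sf)^-\big)-e^+.\]
It is continuous in $s$, tends to $0$ with $\e$, and vanishes when $e=0$. Put $\beta:=G_sf$ and $\vartheta:=(e+d\beta)^-$. Then
\[e+d\beta=\vartheta+R(\vartheta),\qquad\text{hence}\qquad d\big(\vartheta+R(\vartheta)\big)=de .\]
The operator $d$ has injective symbol on anti-self-dual forms, so for small $\vartheta$ the last equation is a quasilinear overdetermined elliptic system. Thus $\vartheta$ is smooth on $\inn U$, and so is $\beta$, because $d^*\beta=0$. Both depend continuously on $s$ in $C^\infty$. They tend to $0$ in $C^\infty(N_j)$ with $\e$, since $e$ vanishes on a fixed neighborhood of $N_j$.

Near $N_j\cup D$ we have $e=\alpha_s-\Theta_s$, so that $\alpha_s+d\beta=\Theta_s+\vartheta+R(\vartheta)$ there. Let $\chi$ be supported in $\inn U$ and equal to $1$ near $N_j\cup D$. Replace $\alpha_s$ by $\alpha_s+d(\chi\beta)$, and deform $\Theta_s$ to $\Theta_s+\chi\vartheta+R(\chi\vartheta)$, using \eqref{graph}. The two families now agree near $N_j\cup D$, and still on all of $V$ for $|s|$ close to $1$. Pulling back by the isotopy \eqref{iso}, as in the proof of Theorem \ref{main}, we make them agree near $N_{j+1}$.

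\subsubsection*{Passing to the limit}
The $j$-th homotopy can be made arbitrarily small in $C^\infty(N_j)$. So the infinite concatenation of these homotopies converges on compact sets, and it ends at a family of closed sections of $\cA$. If all $\alpha_s$ represent the same class, the periods are the same at every stage, and hence in the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
For (i), let $\Theta_s$, $s\in\DD^r$, be a family of sections which are closed for $|s|=1$. Closed forms, and closed forms representing $a$, form convex sets. So the boundary family extends to a family $\alpha_s$ of closed forms, representing $a$ if the boundary family does. Proposition \ref{spinrel} with $N=\emptyset$ shows that all relative homotopy sets of the two inclusions are trivial.

For (ii), the hypothesis allows us to choose a closed form $\alpha$ representing $a$ and equal to $\Theta$ near $N$. Apply the proposition with $r=0$.
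\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The real positive half-spinor bundle has rank $8$, and $V$ has the homotopy type of a complex of dimension at most $7$. So this bundle has a nowhere vanishing section, and $\cA$ has sections. Let $\Theta$ be any one of them and $a$ any class.

By Bryant's theorem \cite{br87} there is a closed section over a ball whose metric has holonomy $\Spin(7)$. The fibers of $\cA$ are connected, so after a homotopy we may assume that $\Theta$ coincides with this section near a ball $N\subset V$. Since $H^4(N)=0$, Theorem \ref{spin}(ii) applies. By the Ambrose--Singer theorem, the holonomy algebra of $\Theta|_N$ is spanned by finitely many curvature endomorphisms transported along fixed paths in $N$. Their linear independence persists under small perturbations. A sufficiently close approximation therefore has holonomy contained in $\Spin(7)$ and of the same dimension, hence equal to $\Spin(7)$.
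\end{proof}

\end{document}
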